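\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\newcommand{\TT}{\mathbb T}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathbf e}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\D}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\newcommand{\proofstep}[1]{\par\smallskip\noindent\textit{#1.}\ }

\title{Global weak solutions and cavitation for the free boundary Euler equations}
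\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an incompressible ideal liquid surrounded by vacuum, under gravity and without surface tension, in a horizontally
periodic tank of dimension $d\ge2$. For every measurable initial region, every bounded incompressible initial velocity and every
$\eps>0$, we construct infinitely many global weak solutions whose energy never exceeds its initial value by more than $\eps$. The
density is a characteristic function, and the pressure is an integrable function that vanishes in the vacuum. For smooth data whose
pressure is negative at some point, in particular whenever the Rayleigh--Taylor coefficient takes a negative value, we obtain
infinitely many global solutions that satisfy the energy inequality exactly. If the vacuum region is connected, this criterion for
nonuniqueness is sharp up to the borderline case. The obstacle to convex integration is that vacuum transmits no stress. We
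estimate the kinetic energy that a mixture of liquid and vacuum needs in order to carry a given stress, and we find a viscosity
whose stress costs arbitrarily little energy but keeps the density of the mixture below that of the liquid for all time.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{The free boundary Euler equations}

Let $d\ge2$, $h>0$, $g\ge0$, let $D=\TT^{d-1}\times(0,h)$, and let $\ee$ be the vertical unit vector. A liquid of unit density occupying
the region $\Omega(t)\subset D$, with free surface $\Gamma(t)=\partial\Omega(t)\cap D$, moves according to
\begin{equation}\label{eq:FB}
\left\{
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p=-g\ee,\qquad \D u=0&&\text{in }\Omega(t),\\
&p=0,\qquad \Gamma(t)\text{ moves with velocity }u&&\text{on }\Gamma(t),\\
&u\cdot\ee=0&&\text{on }\partial\Omega(t)\cap\partial D.
\end{aligned}\right.
\end{equation}
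This is the gravity water wave problem, with vorticity allowed. If $\chi=\mathbf 1_{\Omega(t)}$, and $u$ and $p$ are extended by zero to the
vacuum, then \eqref{eq:FB} takes the conservative form
\begin{equation}\label{eq:cons}
\partial_t\chi+\D u=0,\qquad \partial_tu+\D(u\otimes u)+\nabla p=-g\chi\ee,\qquad (1-\chi)u=0,\qquad(1-\chi)p=0 .
\end{equation}
The two conditions on $\Gamma(t)$ are the jump relations of \eqref{eq:cons}, and \eqref{eq:cons} keeps its meaning when the surface
breaks or changes topology. Smooth solutions conserve the energy
\[
E(t)=\int_D\Big(\frac12|u|^2+g\chi x_d\Big)\dd x .
\]

In its various geometric settings, \eqref{eq:FB} is locally well posed under the Rayleigh--Taylor condition $-\partial_np>0$ on the free
surface, where $n$ is the outer normal \cite{Wu97,Wu99,Lan05,Lin05,CS07,IPTT23}. It can be ill posed when this condition fails
\cite{Ebi87,Hao26}. Small localized irrotational waves exist globally \cite{Wu11,GMS12,IP15,AD15}, whereas large ones can develop splash
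singularities \cite{CCFGG13,CS14}. Global weak solutions are known for a model in which the surface is an elastic structure
\cite{AKT24}. Liu, Pego and Slep\v cev \cite{LPS19} built weak solutions of \eqref{eq:cons}, with $g=0$, out of countably many droplets
that never meet. They point out in their introduction that global existence of weak solutions faces difficulties beyond those of
the Euler equations, such as collisions of droplets, and they leave it aside. We know of no global existence theorem for
\eqref{eq:cons} with general large data, even smooth data. We prove one here.

\subsection{Convex integration and the vacuum}\label{sec:vacuum}

Without a free boundary, global weak solutions come from the convex integration method of De Lellis and Sz\'ekelyhidi
\cite{DLS09,DLS10}. Wiedemann \cite{Wie11} obtained them for all $L^2$ data, with an initial increase of the energy. Sz\'ekelyhidi and
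Wiedemann \cite{SW12} obtained the energy inequality for a dense set of data, and very recently Demmel and Wiedemann \cite{DW26}
obtained it for all data on the torus. For two fluids of positive densities, Gebhard, Kolumb\'an and Sz\'ekelyhidi \cite{GKS21}
computed the relaxation and constructed admissible mixing solutions from the flat Rayleigh--Taylor configuration; see also \cite{GK25}.

In all these works the fluid fills the domain and the pressure is unconstrained. Any error in the momentum equation can then be
written as a pressure plus a positive Reynolds stress, and be cancelled by oscillations of the velocity. In \eqref{eq:cons} both the
pressure and the Reynolds stress must vanish in the vacuum. Weak limits are mixtures with a volume fraction $\rho\in[0,1]$. The bound
$\rho\le1$ has to be enforced by a pressure, which becomes unbounded when two masses of liquid collide or a cavity collapses. A
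subsolution must also be smoothed before it can be perturbed, and smoothing moves this large pressure into the region $\rho<1$,
where it has a cost in energy. The main task of this paper is to keep that cost small uniformly in time.

\subsection{Main results}

Weak solutions are defined in Definition~\ref{def:weak}. They satisfy \eqref{eq:cons} with $\chi\in\{0,1\}$, $u\in L^\infty_tL^2$ and $p$ integrable
on bounded time intervals. We write $E_0$ for the energy of the datum, and call a solution \emph{admissible} if $E(t)\le E_0$ for a.e.\ $t$.
A \emph{bounded datum} consists of a measurable set $\Omega_0$ and a bounded velocity, tangent to the walls, whose divergence is bounded
and vanishes in $\Omega_0$ (Definition~\ref{def:data}).

\begin{theo}[Global existence]\label{thm:A}
For every bounded datum $(\Omega_0,u_0)$ and every $\eps>0$ there are infinitely many weak solutions of \eqref{eq:cons} on $(0,\infty)$ with
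this datum such that
\[
E(t)\le E_0+\eps\qquad\text{for a.e.\ }t>0 .
\]
If $u_0$ is H\"older continuous on $\overline D$, they can be chosen so that in addition $\operatorname{ess\,lim\,sup}_{t\to0}E(t)\le E_0$.
\end{theo}

No smallness, sign condition or regularity of $\Omega_0$ is required. For a large class of smooth data the energy inequality holds
without the error $\eps$. The \emph{initial pressure} of a smooth datum is the solution of
\begin{equation}\label{eq:P0}
-\Delta P_0=\tr\big((\nabla u_0)^2\big)\ \text{ in }\Omega_0,\qquad P_0=0\ \text{ on }\Gamma_0,\qquad\partial_dP_0=-g\ \text{ on }\partial\Omega_0\cap\partial D .
\end{equation}

\begin{theo}[Cavitation]\label{thm:B}
Let $(\Omega_0,u_0)$ be a smooth datum whose initial pressure is negative at some point of $\Omega_0$. Then there are infinitely many
admissible weak solutions on $(0,\infty)$ with this datum, which moreover satisfy $E(t)<E_0$ for a.e.\ $t>0$.
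\end{theo}

The hypothesis holds whenever $-\partial_nP_0<0$ at some point of $\Gamma_0$. Thus smooth data in the Rayleigh--Taylor unstable regime, to which
the classical local theory does not apply, have global admissible solutions. Some hypothesis on the pressure is necessary.

\begin{theo}[Uniqueness under positive pressure]\label{thm:C}
Let $(\Omega(t),U,P)$ be a smooth solution of \eqref{eq:FB} on $[0,T]$ such that $D\setminus\overline{\Omega(t)}$ is connected and
$P\ge c\dist(\cdot,\Gamma(t))$ in $\Omega(t)$, for some $c>0$. Then every admissible weak solution with the same datum coincides with it on $[0,T]$.
\end{theo}

In particular the weak formulation selects the classical solution when the pressure is positive, and the words ``infinitely many''
in Theorem~\ref{thm:A} would be false for $\eps=0$. The Rayleigh--Taylor condition alone does not imply uniqueness
(Remark~\ref{rem:vortex}).

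\begin{cor}\label{cor:D}
\begin{enumerate}[label=(\alph*)]
\item For every $\eps>0$, a smooth solution on $[0,T]$ extends to a weak solution on $(0,\infty)$ with $E\le E_0+\eps$. If its pressure is
negative somewhere at time $T$, it has infinitely many admissible extensions.
\item Let $(\Omega_0,u_0)$ be a smooth datum and $r<\infty$. Then $u_0$ is a limit in $L^r(\Omega_0)$ of velocities $u_0^j$ such that each
$(\Omega_0,u_0^j)$ is a smooth datum with infinitely many global admissible solutions.
\end{enumerate}
\end{cor}

\subsection{Main ideas}

\paragraph{The cost of a stress.} Consider a mixture with volume fraction $\rho$ that is to carry the stress $pI+\Sigma$. We show that it can
be replaced by pure liquid and pure vacuum with an additional kinetic energy density of at most
\begin{equation}\label{eq:price}
(1-\rho)\Big(\frac d2\,p_++\frac d{2(d-1)}\,p_-\Big)+2d|\Sigma| .
\end{equation}
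A large pressure is therefore cheap if there is little vacuum. The microstructure is a sequential laminate, of the kind used for
optimal elastic composites \cite{FM86}, followed by shear layers in the liquid. The passage from laminates to solutions follows
the general methods of \cite{MS03,DLS09}. As in \cite{DW26}, we control only the total energy, and the iteration is strongly Cauchy.

\paragraph{A viscosity with bounded stress.} The stresses of total cost at most $\eps$ form, up to constants, the ball of radius $\eps$ dual to
\[
\Psi=\|\nabla^su\|_{L^\infty}+\Big\|\frac{\D u}{1-\rho}\Big\|_{L^\infty},
\]
where $\nabla^su$ is the symmetric gradient. We let the mixture move under a stress from this ball that dissipates energy at a rate
comparable to $\eps\Psi$, and under no other pressure. The energy then bounds $\int\Psi\dd t$. This integral controls both the distortion of
the flow and the variation of $\log(1-\rho)$ along trajectories, so $\rho$ never reaches $1$. Bulk viscosities with the weight $1/(1-\rho)$
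appear in models of suspensions \cite{LM11,BNP18}. What matters here is that the cost of the stress stays of order $\eps$ at every
time, however violent the motion.

\paragraph{Restarting the construction.} We solve a Galerkin truncation of this model. Its Fej\'er mean is an exact subsolution. The
smoothing does not increase the cost by more than a constant factor as long as $1-\rho$ is comparable to its local averages, and this
is true, for a large enough truncation parameter, until $\int\Psi\dd t$ reaches $1$. At that time we restart from the smoothed state, with a
new parameter chosen after that state. Every early restart consumes a fixed amount of energy, so the restarts do not accumulate.

\paragraph{Rough data.} To leave a characteristic function we average Galilean boosts of a Taylor polynomial in time. This is a
mollification at a scale proportional to $t$, as in \cite[Lemma~3]{DW26}, but the boosts must now be \emph{fast}, to ensure $0\le\rho\le1$. As
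$t\to0$ the resulting large stress becomes a pure pressure in the pure liquid, and so it costs nothing.

\paragraph{Cavitation and sharpness.} Opening voids of total volume $v$ at a pressure $p<0$ releases the energy $|p|v$. By
\eqref{eq:price}, keeping them open costs $\frac d{2(d-1)}|p|v$. There is a net gain for $d\ge3$. For $d=2$ the two amounts are equal, and the
gain appears at the next order in time, because the voids relieve the tension. When the pressure is positive, displacing the liquid
costs energy instead, and a relative energy argument gives Theorem~\ref{thm:C}.

\subsection{Further questions}

The following are not proved here.
\begin{enumerate}
\item \emph{Admissible solutions for all data.} We do not know whether every bounded datum has a solution with $\eps=0$. The argument of
\cite{DW26} takes convex combinations of subsolutions, and the cost \eqref{eq:price} is not convex in $(\rho,p)$.
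\item \emph{Other data and containers.} Section~\ref{sec:layer} uses the boundedness of $u_0$, so general $L^2$ velocities are not covered. The
flat bottom and lid, whose distance $h$ is arbitrary, are treated by reflection.
\item \emph{Regularity of the liquid region.} In our solutions it is only known to be measurable, and the construction sends a small
amount of spray throughout the tank. Surface tension would require a bound on the perimeter.
\item \emph{The borderline case.} Uniqueness remains undecided for smooth solutions whose pressure is nonnegative but does not satisfy
the lower bound of Theorem~\ref{thm:C}.
\end{enumerate}

\subsection{Structure of the paper}

Section~\ref{sec:reduction} defines weak solutions and subsolutions and reduces Theorems~\ref{thm:A} and~\ref{thm:B} to four propositions.
Section~\ref{sec:global} continues local subsolutions to global ones. Sections~\ref{sec:layer} and~\ref{sec:cav} construct the local
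subsolutions, for bounded data and for cavitating data respectively. Section~\ref{sec:unique} proves Theorem~\ref{thm:C}. The convex
integration step is in Appendix~\ref{sec:CI}.

\section{Weak solutions, subsolutions and the reduction}\label{sec:reduction}

\subsection{Notation}\label{sec:notation}

We write $\TT=\RR/\ZZ$ and $a_\pm=\max\{\pm a,0\}$. Matrices carry the Frobenius norm and are ordered as quadratic forms, and $\mathrm{Sym}_d$ is the
space of symmetric matrices. Spatial integrals and norms are over $D$ unless stated otherwise.

Let $\tilde D=\TT^{d-1}\times(\RR/2h\ZZ)$, and let $\mathsf r$ be the reflection $x_d\mapsto-x_d$. A scalar, vector or matrix field on $\tilde D$ is
\emph{equivariant} if $\rho\circ\mathsf r=\rho$, $m\circ\mathsf r=\mathsf rm$ or $S\circ\mathsf r=\mathsf rS\mathsf r$, respectively. Fields on $D$ are identified
with their equivariant extensions. In particular $V$ is the extension of $gx_d$, and $b=-\nabla V$ that of $-g\ee$.

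We use two antidivergences. For a vector field $f$ of zero mean on $\tilde D$, and for an equivariant vertical field $f=f_d\ee$, respectively,
\[
\mathcal Rf=2\nabla^s\Delta^{-1}f-(\D\Delta^{-1}f)I,\qquad\mathcal Tf=\Big(\int_0^{x_d}f_d\dd x_d'\Big)\ee\otimes\ee .
\]
Both take values in $\mathrm{Sym}_d$, preserve equivariance, and have divergence $f$. The operators $\Delta^{-1}$, $\nabla\Delta^{-1}$ and $\mathcal R$ are
convolutions with integrable kernels, and $\|\mathcal Tf\|_{L^r}\le h\|f\|_{L^r}$ for $1\le r\le\infty$.

\subsection{Weak solutions}

\begin{defin}[Data]\label{def:data}
A \emph{bounded datum} is a measurable set $\Omega_0\subset D$ with $0<|\Omega_0|<|D|$ and a field $u_0\in L^\infty(D;\RR^d)$ such that, for some
$f\in L^\infty(D)$ vanishing a.e.\ in $\Omega_0$,
\[
\int u_0\cdot\nabla\psi=-\int f\psi\qquad\text{for all }\psi\in C^1(\overline D).
\]
A \emph{smooth datum} is a smoothly bounded open set $\Omega_0\subset D$ for which $\Gamma_0=\partial\Omega_0\cap D$ is compact and nonempty, with a
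divergence-free field $u_0\in C^\infty(\overline{\Omega_0})$ tangent to $\partial D$. We put $\chi_0=\mathbf 1_{\Omega_0}$ and $E_0=\int_{\Omega_0}(\frac12|u_0|^2+gx_d)$.
\end{defin}

Only the values of $u_0$ in $\Omega_0$ enter the problem. Any smooth extension of the velocity tangent to $\partial D$ turns a smooth datum into
a bounded one. A \emph{smooth solution} is a smooth family of smooth data solving \eqref{eq:FB}.

\begin{defin}[Weak solutions]\label{def:weak}
A weak solution on $(0,\infty)$ with datum $(\Omega_0,u_0)$ is a triple $(\chi,u,p)$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\chi\in\{0,1\}$ a.e., $u\in L^\infty(0,\infty;L^2)$, and $p\in L^1((0,T)\times D)$ for every $T<\infty$;
\item $u=0$ and $p=0$ a.e.\ on $\{\chi=0\}$;
\item with $(\rho,m,S)=(\chi,u,u\otimes u+pI)$ and $(\rho_0,m_0)=(\chi_0,\chi_0u_0)$,
\begin{equation}\label{eq:weak}
\begin{aligned}
&\int\rho_0\psi(0)\dd x+\iint\big(\rho\,\partial_t\psi+m\cdot\nabla\psi\big)\dd x\dd t=0,\\
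&\int m_0\cdot\varphi(0)\dd x+\iint\big(m\cdot\partial_t\varphi+S:\nabla\varphi+\rho\,b\cdot\varphi\big)\dd x\dd t=0
\end{aligned}
\end{equation}
for all $\psi,\varphi\in C^1_c([0,\infty)\times\overline D)$ with $\varphi\cdot\ee=0$ on $\partial D$.
\end{enumerate}
\end{defin}

The test fields need not be divergence-free. By approximation they may be taken Lipschitz. Since they extend to Lipschitz
equivariant fields, \eqref{eq:weak} is equivalent to the Cauchy problem on $\tilde D$ for
\begin{equation}\label{eq:lin}
\partial_t\rho+\D m=0,\qquad\partial_tm+\D S=\rho b .
\end{equation}
Solutions of \eqref{eq:lin} on adjacent time intervals can be concatenated if $(\rho,m)$ match at the junction.

\subsection{Subsolutions and the relaxed energy}

A \emph{state} is a triple $z=(\rho,m,S)\in[0,1]\times\RR^d\times\mathrm{Sym}_d$ with $m=0$ if $\rho=0$; in that case we set $m\otimes m/\rho=0$ and
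$|m|^2/\rho=0$. Let $R=S-m\otimes m/\rho$, and let $\lambda$ be the smallest eigenvalue of $R$. We define
\begin{equation}\label{eq:W}
c(z)=\frac12\tr(R-\lambda I)+(1-\rho)\Big(\frac d2\lambda_++\frac d{2(d-1)}\lambda_-\Big),\qquad W(z)=\frac{|m|^2}{2\rho}+c(z).
\end{equation}
Weak solutions take their values in the set of \emph{pure states}
\[
K=\{0\}\cup\{(1,u,u\otimes u+pI):\ u\in\RR^d,\ p\in\RR\},
\]
on which $W=\frac12|m|^2$.

\begin{lem}\label{lem:W}
Let $\omega(\rho,\lambda)=\rho\lambda-\frac d{d-1}(1-\rho)\lambda_-$.
\begin{enumerate}[label=(\alph*)]
\item $W(z)=\frac12\tr S-\frac d2\omega(\rho,\lambda)$. The function $\omega$ is nondecreasing and $2$-Lipschitz in $\lambda$, and $|\partial_\rho\omega|\le|\lambda|$.
\item If $S=S_++pI+\Sigma$ with $S_+\ge m\otimes m/\rho$, then
\[
W(z)\le\frac12\tr S_++(1-\rho)\Big(\frac d2p_++\frac d{2(d-1)}p_-\Big)+2d|\Sigma| .
\]
\end{enumerate}
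\end{lem}

\begin{proof}
Part (a) follows from $\omega=\rho\lambda_+-(1+\frac{1-\rho}{d-1})\lambda_-$. In (b) we have $\lambda\ge p-|\Sigma|$, so $\omega(\rho,\lambda)\ge\omega(\rho,p)-2|\Sigma|$.
Insert this and $\tr S\le\tr S_++dp+\sqrt d|\Sigma|$ into (a).
\end{proof}

\begin{defin}[Subsolutions]\label{def:sub}
A subsolution on $(0,T)$, $T\le\infty$, with datum $(\rho_0,m_0)$ is a field of states $z$, with $S$ and $|m|^2/\rho$ integrable on bounded time
intervals, that satisfies \eqref{eq:weak} for test functions supported in $t<T$. Its energy is
\[
\EE[z](t)=\int\big(W(z)+\rho V\big)(t)\dd x .
\]
It is \emph{strict} if, on an open subset of $(0,T)\times D$ of full measure, $z$ is continuous and $0<\rho<1$. It is \emph{regular} if $z$ is
continuous on an open subset of full measure, $z\in C((0,T);L^1)$, and $z$ and $|m|^2/\rho$ are bounded.
\end{defin}

\subsection{The reduction}

In the next four statements all subsolutions have the datum $(\chi_0,\chi_0u_0)$, where $(\Omega_0,u_0)$ is a bounded datum.

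\begin{prop}[Convex integration]\label{prop:CI}
Let $z$ be a strict subsolution on $(0,\infty)$ with $\EE[z]$ bounded, and let $\eta$ be a bounded, positive, continuous function on
$(0,\infty)$. Then there are infinitely many weak solutions with the same datum and $E(t)\le\EE[z](t)+\eta(t)$ for a.e.\ $t$.
\end{prop}

\begin{prop}[Global continuation]\label{prop:cont}
Let $z$ be a regular subsolution on $(0,T)$, and suppose that $\EE[z](t)\le\bar E-c_0t^4$ for all small $t>0$, with $c_0>0$. Then there are
$\tau>0$ and a strict subsolution $\hat z$ on $(0,\infty)$ such that
\[
\EE[\hat z](t)\le\bar E-\frac{c_0}4\min\{t,\tau\}^4\quad\text{for a.e.\ }t>0,\qquad\EE[\hat z](t)\le\EE[z](t)+Ct^5\quad\text{for }t<\tau/2 .
\]
\end{prop}

\begin{prop}[Initial layer]\label{prop:layer}
For every $\eps>0$ there is a regular subsolution on some interval $(0,T)$ with $\limsup_{t\to0}\EE[z](t)\le E_0+\eps$. If $u_0$ is H\"older
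continuous, this holds with $\eps=0$.
\end{prop}

\begin{prop}[Cavitating subsolution]\label{prop:cav}
Under the hypotheses of Theorem~\ref{thm:B}, there are $c_0>0$ and a regular subsolution on some interval $(0,T)$ with
$\EE[z](t)\le E_0-c_0t^4$.
\end{prop}

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}

For Theorem~\ref{thm:A}, take $z$ from Proposition~\ref{prop:layer} with $\eps/2$, or with $0$ in the H\"older case, and put $\bar E=E_0+\eps$,
$c_0=1$. For Theorem~\ref{thm:B}, take $z$ and $c_0$ from Proposition~\ref{prop:cav} and put $\bar E=E_0$. In both cases apply
Proposition~\ref{prop:cont}, and then Proposition~\ref{prop:CI} with $\eta(t)=\frac{c_0}8\min\{t,\tau\}^4$. The resulting solutions satisfy
$E(t)<\bar E$ for a.e.\ $t>0$, and $E(t)\le\EE[z](t)+Ct^4$ for a.e.\ $t<\tau/2$.
\qed

\subsection{Proof of Corollary~\ref{cor:D}}

For (a), apply Theorem~\ref{thm:A} or~\ref{thm:B} to the state at time $T$ and concatenate.

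For (b), let $w\in C_c^\infty(\RR^d;\RR^d)$ be divergence-free and nonzero, and let $p_w=O(|y|^{-d})$ solve $-\Delta p_w=\D\D(w\otimes w)$ in $\RR^d$.
Testing with the strictly convex function $\phi=(1+|y|^2)^{1/2}$ gives
\[
\int_{\RR^d}p_w\Delta\phi=-\int_{\RR^d}w\otimes w:\nabla^2\phi<0 ,
\]
so $p_w(y_*)<0$ for some $y_*$. Fix $x_*\in\Omega_0$ and multiply $w$ by a constant so that $P_0(x_*)+p_w(y_*)<0$. Let $w_s=w((\cdot-x_*)/s)$,
which tends to zero in every $L^r$, $r<\infty$, as $s\to0$. Let $P_s$ be the initial pressure of $u_0+w_s$. The function
$Q_s=P_s-P_0-p_w((\cdot-x_*)/s)$ solves $-\Delta Q_s=2\D(w_s\cdot\nabla u_0)$, with smooth boundary data of size $O(s^d)$. Hence $Q_s\to0$ in
$W^{1,2d}(\Omega_0)$, and so uniformly. Thus $P_s(x_*+sy_*)<0$ for small $s$, and Theorem~\ref{thm:B} applies.
\qed

\section{Global continuation of subsolutions}\label{sec:global}

In this section all fields are equivariant fields on $\tilde D$. We write
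\[
\HH(\rho,m)=\int\Big(\frac{|m|^2}{2\rho}+\rho V\Big)\dd x ,
\]
so that $0\le\HH(\rho,m)\le\EE[z]$.

\subsection{Gluing and Fej\'er means}

\begin{lem}[Gluing]\label{lem:glue}
Let $z^0,z^1$ be bounded solutions of \eqref{eq:lin}, continuous in time with values in $L^1$. Write $([\rho],[m],[S])=z^1-z^0$, and assume
that $[\rho]$ and $[m]$ have zero mean on $\tilde D$. Let $\zeta=\zeta(t)$ be smooth. Then
\[
z=(1-\zeta)z^0+\zeta z^1+\Big(0,\ -\zeta'\nabla\Delta^{-1}[\rho],\ -\zeta'\mathcal R[m]+\big(\zeta''\Delta^{-1}[\rho]-\zeta'\Delta^{-1}\D[m]\big)I\Big)
\]
solves \eqref{eq:lin}. The last term is continuous in $(t,x)$. At each time its $L^r$ norm, $1\le r\le\infty$, is at most
$C(|\zeta'|+|\zeta''|)\|z^1-z^0\|_{L^r}$.
\end{lem}

\begin{proof}
The combination $(1-\zeta)z^0+\zeta z^1$ leaves the errors $\zeta'[\rho]$ and $\zeta'[m]$ in the two equations. The correction of the momentum
cancels the first. Its time derivative is $-\nabla(\zeta''\Delta^{-1}[\rho]-\zeta'\Delta^{-1}\D[m])$, because $\partial_t[\rho]=-\D[m]$. The correction of the
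stress cancels this gradient and $\zeta'[m]$. The remaining assertions hold because the kernels are integrable.
\end{proof}

Let $\mathcal V_N$ be the space of equivariant vector-valued trigonometric polynomials on $\tilde D$ of degree at most $N$ in each variable. Let
$F_N$ be the product Fej\'er kernel. It is a nonnegative approximate identity, even in each variable, and its Fourier coefficients
are nonzero exactly on the modes of degree at most $N$. For $z=(\rho,m,S)$ with $0\le\rho\le1$, set
\[
\mathcal F_Nz=(F_N*\rho,\ F_N*m,\ F_N*S+\Sigma_N),\qquad\Sigma_N=\mathcal T\big((F_N*\rho)b-F_N*(\rho b)\big).
\]

\begin{lem}[Fej\'er means]\label{lem:fejer}
If $z$ satisfies the first equation of \eqref{eq:lin}, and the second when tested against $\mathcal V_N$, then $\mathcal F_Nz$ solves \eqref{eq:lin}.
Moreover $\|\Sigma_N\|_{L^\infty}\le2gh$, and there are numbers $\kappa_N\to0$, independent of $z$, such that
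\[
\|\Sigma_N\|_{L^1}+\Big|\int(F_N*\rho-\rho)V\Big|\le\kappa_N .
\]
\end{lem}

\begin{proof}
The residual of the second equation is equivariant and annihilates $\mathcal V_N$. Hence its Fourier coefficients of degree at most $N$
vanish, and convolution with $F_N$ removes it. The term $\Sigma_N$ restores the form of the force. The argument of $\mathcal T$ is bounded by
$\int_{\tilde D}F_N(y)|b(x)-b(x-y)|\dd y$, which is at most $2g$ and tends to zero in $L^1$. Finally,
$|\int(F_N*\rho-\rho)V|\le\|F_N*V-V\|_{L^1}$.
\end{proof}

\subsection{A viscosity with bounded stress}

For a continuous scalar or matrix field $A$, define
\[
\mathcal J(A)=\frac{w_AA}{\int w_A|A|+(1-\|A\|_{L^\infty})_+},\qquad w_A=\Big(|A|-\frac12\|A\|_{L^\infty}\Big)_+ .
\]
The denominator is positive for every $A$, so $\mathcal J$ is locally Lipschitz in the uniform norm. It preserves equivariance. Since
$|A|\ge\frac12\|A\|_{L^\infty}$ on the support of $w_A$,
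\begin{equation}\label{eq:J}
\|\mathcal J(A)\|_{L^1}\le1,\qquad\int\mathcal J(A):A\ge\frac12\big(\|A\|_{L^\infty}-1\big)_+ .
\end{equation}
Given $\eps>0$, a continuous density $0<\varrho<1$ and a smooth velocity $u$, let
\[
\sigma=\eps\mathcal J(\nabla^su)+qI,\qquad q=\frac\eps{1-\varrho}\,\mathcal J\Big(\frac{\D u}{1-\varrho}\Big),\qquad
\Psi=\|\nabla^su\|_{L^\infty}+\Big\|\frac{\D u}{1-\varrho}\Big\|_{L^\infty}.
\]
By \eqref{eq:J},
\begin{equation}\label{eq:sigma}
\|\sigma-qI\|_{L^1}\le\eps,\qquad\int(1-\varrho)|q|\le\eps,\qquad\int\sigma:\nabla u\ge\frac\eps2(\Psi-2)_+ .
\end{equation}

\subsection{One step of the construction}

We call $(\rho,m)$ a \emph{polynomial pair} if both are equivariant trigonometric polynomials and $0<\rho<1$ on $\tilde D$.

\begin{lem}\label{lem:step}
Let $(\bar\rho,\bar m)$ be a polynomial pair, $\bar\HH=\HH(\bar\rho,\bar m)$, and $\eps,\eta>0$. There are $\tau\in(0,\frac14]$ and a strict subsolution $z$,
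continuous on $[0,\tau]\times\overline D$, with datum $(\bar\rho,\bar m)$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\EE[z](t)\le\bar\HH+\eta+11d\eps$ on $[0,\tau]$;
\item $(\rho,m)(\tau)$ is a polynomial pair, and $\HH(\rho(\tau),m(\tau))\le\bar\HH+\eta$;
\item if $\tau<\frac14$, then $\HH(\rho(\tau),m(\tau))\le\bar\HH+\eta-\eps/4$.
\end{enumerate}
\end{lem}

\begin{proof}
All lower bounds on $N$ below depend only on $(\bar\rho,\bar m)$ and $\eta$.

\proofstep{Step 1: initial values}
For $N$ larger than the degrees of $\bar\rho$ and $\bar m$, let $\varrho_0,\mu_0$ be the polynomials of the same degrees with $F_N*\varrho_0=\bar\rho$ and
$F_N*\mu_0=\bar m$. As $N\to\infty$, they converge to $\bar\rho,\bar m$ in $C^1$. So there are $\alpha,L>0$ such that, for all large $N$,
\[
\alpha\le\varrho_0\le1-\alpha,\qquad\|\nabla\varrho_0\|_{L^\infty}\le L,\qquad\HH(\varrho_0,\mu_0)\le\bar\HH+\eta/2 .
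\]
Define $u(0)\in\mathcal V_N$ by $\int\varrho_0u(0)\cdot\varphi=\int\mu_0\cdot\varphi$ for all $\varphi\in\mathcal V_N$. Then $F_N*(\varrho_0u(0))=\bar m$. Taking $\varphi=u(0)$ and
using the Cauchy--Schwarz inequality gives $\int\varrho_0|u(0)|^2\le\int|\mu_0|^2/\varrho_0$.

\proofstep{Step 2: the Galerkin system}
We look for $u(t)\in\mathcal V_N$ and $0<\varrho<1$, with these initial values, such that
\begin{equation}\label{eq:galerkin}
\partial_t\varrho+\D(\varrho u)=0,\qquad
\frac{\mathrm d}{\mathrm dt}\int\varrho u\cdot\varphi=\int\big((\varrho u\otimes u-\sigma):\nabla\varphi+\varrho b\cdot\varphi\big)\quad(\varphi\in\mathcal V_N).
\end{equation}
A local solution is obtained by the usual fixed point argument for compressible fluids, as in \cite{FNP01}. Indeed, for given
$u\in C([0,T];\mathcal V_N)$ the first equation is solved along characteristics. On bounded sets of velocities, $u\mapsto\varrho$ is Lipschitz into
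$C([0,T]\times\tilde D)$ with constant $O(T)$. The mass matrix $\int\varrho\,\varphi\cdot\varphi'$ is invertible, and $\sigma$ is locally Lipschitz in
$(\varrho,u)$. So the second equation, integrated in time, defines a contraction for small $T$. The solution $u$ is $C^1$ in time. Testing
with $u$ gives
\begin{equation}\label{eq:diss}
\frac{\mathrm d}{\mathrm dt}\HH(\varrho,\varrho u)=-\int\sigma:\nabla u\le-\frac\eps2(\Psi-2)_+ .
\end{equation}

Let $X_t$ be the flow of $u$, lifted to $\RR^d$. Along trajectories,
\[
\frac{\mathrm d}{\mathrm dt}\log\varrho=-\D u,\qquad\frac{\mathrm d}{\mathrm dt}\log(1-\varrho)=\varrho\,\frac{\D u}{1-\varrho},\qquad
\Big|\frac{\mathrm d}{\mathrm dt}\log|X_t(x)-X_t(y)|\Big|\le\|\nabla^su\|_{L^\infty}.
\]
All three are bounded by $\Psi$ in absolute value. Hence, as long as $\int_0^t\Psi\le1$, the functions $\varrho$ and $1-\varrho$ change by a factor of
at most $3$ along trajectories, and $X_t^{-1}$ is $3$-Lipschitz. During that time $\alpha/3\le\varrho\le1-\alpha/3$, and \eqref{eq:diss} bounds $u$ in the
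finite-dimensional space $\mathcal V_N$, so the solution can be continued. It therefore exists on $[0,\tau]$, where $\tau$ is the smaller of
$\frac14$ and the first time at which $\int_0^t\Psi=1$. By \eqref{eq:diss},
\begin{equation}\label{eq:drop}
\HH(\varrho,\varrho u)\le\bar\HH+\frac\eta2\ \text{ on }[0,\tau],\qquad
\HH(\varrho,\varrho u)(\tau)\le\bar\HH+\frac\eta2-\frac\eps4\ \text{ if }\tau<\frac14 .
\end{equation}

\proofstep{Step 3: the void fraction is comparable to its averages}
Let $t\le\tau$ and $\phi=(1-\varrho_0)\circ X_t^{-1}$. Then $\phi\ge\alpha$, $\phi$ is $3L$-Lipschitz, and $\phi/3\le1-\varrho\le3\phi$. These bounds do not depend
on $N$. Take $N$ so large that $6L\int_{\tilde D}\dist(y,0)F_N(y)\dd y\le\alpha$. Then $F_N*F_N*\phi\le\phi+\alpha\le2\phi$, and so
\begin{equation}\label{eq:A1}
F_N*F_N*(1-\varrho)\le18(1-\varrho)\qquad\text{on }[0,\tau]\times\tilde D .
\end{equation}

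\proofstep{Step 4: the subsolution}
Set $z=(\rho,m,S)=\mathcal F_N(\varrho,\varrho u,\varrho u\otimes u-\sigma)$. By Lemma~\ref{lem:fejer} it is a continuous strict subsolution. Its datum is
$(\bar\rho,\bar m)$, and $(\rho,m)(t)$ is a polynomial pair for each $t$. We have $S=S_++pI+\Sigma$ with
\[
S_+=F_N*(\varrho u\otimes u),\qquad p=-F_N*q,\qquad\Sigma=\Sigma_N-F_N*(\sigma-qI).
\]
The Cauchy--Schwarz inequality gives $S_+\ge m\otimes m/\rho$, and $\int\tr S_+=\int\varrho|u|^2$. By \eqref{eq:sigma} and \eqref{eq:A1},
\[
\|\Sigma\|_{L^1}\le\eps+\kappa_N,\qquad\int(1-\rho)|p|\le\int|q|\,F_N*F_N*(1-\varrho)\le18\eps .
\]
Lemmas~\ref{lem:W}(b) and~\ref{lem:fejer} now yield
\[
\EE[z]\le\HH(\varrho,\varrho u)+11d\eps+2d\kappa_N,\qquad\HH(\rho,m)\le\HH(\varrho,\varrho u)+\kappa_N .
\]
For $N$ so large that $2d\kappa_N\le\eta/2$, (i)--(iii) follow from \eqref{eq:drop}.
\end{proof}

The cost $11d\eps$ appears in (i) but not in (ii). It does not add up when the step is repeated.

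\begin{cor}\label{cor:global}
For every polynomial pair $(\bar\rho,\bar m)$ and every $\eta>0$ there is a strict subsolution on $(0,\infty)$ with this datum and
$\EE[z]\le\HH(\bar\rho,\bar m)+2\eta$.
\end{cor}

\begin{proof}
Put $\eps=\eta/(11d)$. For $n=1,2,\dots$, apply Lemma~\ref{lem:step} with $\eps$ and $2^{-n}\eta$, each time from the final pair of the previous
step. The energy bound follows from (i) and (ii). Since $\HH\ge0$, (ii) and (iii) show that at most $4(\HH(\bar\rho,\bar m)+\eta)/\eps$ steps are
shorter than $\frac14$. Hence the steps cover $(0,\infty)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cont}}

\proofstep{Step 1: mixing with a uniform state}
Let $\rho_*=|\Omega_0|/|D|\in(0,1)$ and $m_*$ be the means of $\rho$ and $m$ over $\tilde D$. They are constant in time, since $\rho b$ has zero mean by
equivariance. The field $(\rho_*,m_*,-\rho_*VI)$ solves \eqref{eq:lin}. Glue $z$ to it by Lemma~\ref{lem:glue}, with $\zeta=t^7$ and $t<\min\{T,1\}$.
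The result $z'$ has the same datum as $z$, and
\[
\rho'=(1-\zeta)\rho+\zeta\rho_*,\qquad m'=(1-\zeta)m+\tilde m,\qquad|\tilde m|\le Ct^6,\qquad|S'-S|\le Ct^5 .
\]
In particular $\zeta\rho_*\le\rho'\le1-\zeta(1-\rho_*)$. By the Cauchy--Schwarz inequality,
\[
\frac{m'\otimes m'}{\rho'}\le(1-\zeta)\frac{m\otimes m}\rho+\frac{\tilde m\otimes\tilde m}{\zeta\rho_*}\le\frac{m\otimes m}\rho+Ct^5I .
\]
So $z'$ is regular and strict, and $\lambda(z')\ge\lambda(z)-Ct^5$. Since $\lambda(z)$ is bounded, Lemma~\ref{lem:W}(a) gives $\EE[z']\le\EE[z]+Ct^5$. Fix $\tau$
so small that $\EE[z'](t)\le\bar E-\frac{c_0}2t^4$ on $(0,\tau]$.

\proofstep{Step 2: reaching a polynomial pair}
On $[\tau/2,\tau]$, glue $z'$ to $\mathcal F_Nz'$ with a fixed cutoff $\zeta$ with values in $[0,1]$, equal to $0$ near $\tau/2$ and to $1$ near $\tau$. Call
the result $z^N$. The fields $z^N$ are bounded uniformly in $N$, and their densities lie in a fixed compact subinterval of $(0,1)$. The
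function $W$ is Lipschitz on such a set of states. Since $\{z'(t):\tau/2\le t\le\tau\}$ is compact in $L^1$, Lemmas~\ref{lem:glue}
and~\ref{lem:fejer} give $z^N(t)\to z'(t)$ in $L^1$, uniformly in $t$. Thus, for large $N$, $z^N$ is strict and
$\EE[z^N](t)\le\bar E-\frac{c_0}3t^4$ on $[\tau/2,\tau]$.

\proofstep{Step 3: conclusion}
At time $\tau$, the density and momentum of $z^N$ form a polynomial pair with $\HH\le\bar E-\frac{c_0}3\tau^4$. Continue from it by
Corollary~\ref{cor:global}, with $\eta=c_0\tau^4/24$. The concatenation of the three pieces is $\hat z$.
\qed

\section{Rough data: proof of Proposition~\ref{prop:layer}}\label{sec:layer}

On $\tilde D$ we have $\D u_0=f$, with $|f|\le\|f\|_{L^\infty}(1-\chi_0)$.

\proofstep{Step 1: a Taylor polynomial}
Choose a smooth equivariant $\mathrm{Sym}_d$-valued field $A_0$ with $2d\|A_0-u_0\otimes u_0\|_{L^1}\le\eps$. If $u_0$ is H\"older continuous, so is its
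extension, and we take $A_0=u_0\otimes u_0$. In both cases $q=-\Delta^{-1}\D\D A_0$ is bounded. The bounded field $A=A_0+(q-V)I$ satisfies
$\D(\D A-b)=0$. For a bounded function $a$, define the distributions
\[
\rho^a=a-t\D(au_0)+\frac{t^2}2\D\big(\D(aA)-ab\big),\qquad m^a=au_0-t\big(\D(aA)-ab\big),\qquad S^a=aA .
\]
They are linear in $a$, and
\begin{equation}\label{eq:taylor}
\partial_t\rho^a+\D m^a=0,\qquad\partial_tm^a+\D S^a=ab,\qquad\rho^1=1-tf .
\end{equation}

\proofstep{Step 2: averaging over boosts}
Let $G$ be the probability density on $\RR^d$ proportional to $\exp(-\sqrt{1+|\xi|^2/L^2})$, with $L\ge1$. It satisfies $|\nabla^jG|\le CL^{-j}G$ for
$j=1,2$. Put
\[
\big(\rho[a],m[a],S[a]\big)(t,x)=\int_{\RR^d}\big(\rho^a,\ m^a+\rho^a\xi,\ S^a+m^a\otimes\xi+\xi\otimes m^a+\rho^a\xi\otimes\xi\big)(t,x-t\xi)\,G(\xi)\dd\xi .
\]
For $t>0$ these are convolutions with Schwartz functions, hence smooth. The left sides of the first two equations in
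\eqref{eq:taylor} are Galilean invariant. So the averages satisfy the same two equations, with the force
$\beta[a]=\int(ab)(x-t\xi)G\dd\xi$ in place of $ab$.

Every spatial derivative in $\rho^a$ and $m^a$ comes with a factor $t$, and
\[
\int t(\partial_j\phi)(x-t\xi)H(\xi)\dd\xi=\int\phi(x-t\xi)\,\partial_jH(\xi)\dd\xi .
\]
We use this identity to move all derivatives onto $G$, $\xi_iG$ or $\xi_i\xi_jG$. With the functions of $x$ evaluated at $x-t\xi$, we get
\[
\rho[a]=\int a\Big(G-u_0\cdot\nabla G+\frac12A:\nabla^2G-\frac t2\,b\cdot\nabla G\Big)\dd\xi .
\]
Fix $L$ so large that the bracket is at least $G/2$ for $t\le1$. Write $(\rho,m,S)=(\rho,m,S)[\chi_0]$. By the same identity,
\begin{equation}\label{eq:kernelbounds}
\rho\ge\frac12\int\chi_0G\dd\xi,\qquad|m|\le C\int\chi_0(1+|\xi|)G\dd\xi,\qquad|S|\le C .
\end{equation}
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:kin}
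\frac{|m|^2}\rho\le C\int\chi_0(x-t\xi)(1+|\xi|)^2G\dd\xi\le C .
\end{equation}
Moreover, by the last identity in \eqref{eq:taylor},
\[
1-\rho=\rho[1-\chi_0]+t\int fG\dd\xi\ge\Big(\frac12-t\|f\|_{L^\infty}\Big)\int(1-\chi_0)G\dd\xi\ge0
\]
for small $t$. The force $\beta[\chi_0]$ is vertical and equivariant. Therefore
\[
z=\big(\rho,\ m,\ S+\mathcal T(\rho b-\beta[\chi_0])\big)
\]
solves \eqref{eq:lin} for small $t>0$ and has the properties required of a regular subsolution.

\proofstep{Step 3: the limit $t\to0$}
Translations are continuous in $L^1$. So, in the limit, all functions of $x$ may be evaluated at $x$ instead of $x-t\xi$. The terms with
a derivative in $\xi$, or odd in $\xi$, then integrate to zero, and the terms with a remaining factor $t$ vanish. Writing
$\int\xi\otimes\xi\,G\dd\xi=\theta I$, we find that $\rho b-\beta[\chi_0]\to0$ and
\[
z(t)\to z_0:=\chi_0\,(1,u_0,A+\theta I)\qquad\text{in }L^1 .
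\]
In particular $z$ has the right datum. Moreover $m\otimes m/\rho\to\chi_0u_0\otimes u_0$ in measure: on $\Omega_0$ because $\rho\to1$, and on its
complement by the first inequality in \eqref{eq:kin}. By Lemma~\ref{lem:W}(a) and bounded convergence,
$\EE[z](t)\to\int(W(z_0)+\chi_0V)$. Outside $\Omega_0$ we have $W(z_0)=0$. On $\Omega_0$ the density is $1$ and
\[
A+\theta I=u_0\otimes u_0+(q-V+\theta)I+(A_0-u_0\otimes u_0).
\]
Lemma~\ref{lem:W}(b) gives $W(z_0)\le\frac12|u_0|^2+2d|A_0-u_0\otimes u_0|$ there, which proves the proposition.
\qed

\section{Cavitation: proof of Proposition~\ref{prop:cav}}\label{sec:cav}

Choose $\beta\in C_c^\infty(\Omega_0)$, supported in $\{P_0<0\}$, with $\beta\ge0$ and $\int\beta=1$. Put $\alpha=-\int\beta P_0>0$. Let $M>0$ be a parameter. We
construct a motion in which the liquid expands slightly on the support of $\beta$. Only finitely many Taylor coefficients in time are
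needed, so no well-posedness theory is used.

\proofstep{Step 1: an approximate Lagrangian solution}
On $\overline{\Omega_0}$ we look for
\[
X=y+tu_0+\sum_{k=2}^6t^kX_k(y),\qquad\pi=\sum_{k=0}^4t^k\pi_k(y),
\]
with $\pi_k=0$ on $\Gamma_0$ and $X_k\cdot\ee=0$ on $\partial\Omega_0\cap\partial D$, such that
\begin{equation}\label{eq:lagr}
r:=\partial_t^2X+\cof(\nabla X)\nabla\pi+g\ee=O(t^5),\qquad J:=\det\nabla X=1+Mt^3\beta+t^5+O(t^7).
\end{equation}
The coefficient of $t$ in $J$ is $\D u_0=0$. For $0\le k\le4$, the coefficient of $t^k$ in the first equation and that of $t^{k+2}$ in the second
give
\[
(k+2)(k+1)X_{k+2}+\nabla\pi_k=B_k,\qquad\D X_{k+2}=H_k ,
\]
where $B_k$ and $H_k$ are smooth and determined by the coefficients found earlier. Eliminating $X_{k+2}$ gives a Poisson equation for
$\pi_k$, with $\pi_k=0$ on $\Gamma_0$ and $\partial_d\pi_k=B_k\cdot\ee$ on $\partial\Omega_0\cap\partial D$. These two parts of the boundary are disjoint compact sets, and
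every component of $\Omega_0$ meets $\Gamma_0$ along its boundary. So there is a unique smooth solution, and \eqref{eq:lagr} follows by induction.

For $k=0$ we have $B_0=-g\ee$ and $H_0=\frac12\tr((\nabla u_0)^2)$, so $\pi_0=P_0$. The parameter $M$ first appears through the term $M\beta$ in $H_1$.
Hence $\pi_1=\pi_1^0+6Mw$, where $\pi_1^0$ does not depend on $M$, and $-\Delta w=\beta$ with homogeneous boundary conditions. Since
$\int\beta w=\int_{\Omega_0}|\nabla w|^2>0$, we can fix $M$ so large that
\[
\gamma:=\int\beta\pi_1>0 .
\]
Finally we add to $X$ a horizontal translation of size $O(t^7)$, chosen so that the horizontal components of $\int_{\Omega_0}r\dd y$ vanish. This
does not change $\nabla X$, and \eqref{eq:lagr} remains true.

\proofstep{Step 2: the subsolution}
For small $t$, $X(t,\cdot)$ is a diffeomorphism of $\Omega_0$ onto a region $\Omega(t)\subset D$, it maps each wetted wall to itself, and $J\ge1$. Define
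$\rho,v,p,f$ on $\Omega(t)$ by
\[
\rho\circ X=1/J,\qquad v\circ X=\partial_tX,\qquad p\circ X=\pi,\qquad f\circ X=r/J,
\]
and extend them by zero to $D$. The free boundary moves with $v$, and $p$ vanishes on it. Therefore, on $\tilde D$,
\[
\partial_t\rho+\D(\rho v)=0,\qquad\partial_t(\rho v)+\D(\rho v\otimes v)+\nabla p=\rho b+f .
\]
The field $f=O(t^5)$ has zero mean on $\tilde D$: horizontally by the last adjustment, and vertically by equivariance. So
$z=(\rho,\rho v,\rho v\otimes v+pI-\mathcal Rf)$ is a regular subsolution with datum $(\chi_0,\chi_0u_0)$.

\proofstep{Step 3: the energy}
We have $\partial_tJ=3Mt^2\beta+O(t^4)$ and $\int\beta\pi=-\alpha+\gamma t+O(t^2)$. Hence
\[
\frac{\mathrm d}{\mathrm dt}\HH(\rho,\rho v)=\int_{\Omega(t)}(p\D v+f\cdot v)\dd x=\int_{\Omega_0}\pi\,\partial_tJ\dd y+O(t^5)=3Mt^2(-\alpha+\gamma t)+O(t^4),
\]
that is,
\[
\HH(\rho,\rho v)=E_0-M\alpha t^3+\frac34M\gamma t^4+O(t^5).
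\]
Next, $(1-\rho)\dd x=(J-1)\dd y$ on $\Omega(t)$, and $\pi<0$ on the support of $\beta$ for small $t$. Since $\frac d{2(d-1)}\le1$,
\[
\int(1-\rho)\Big(\frac d2p_++\frac d{2(d-1)}p_-\Big)\dd x\le-Mt^3\int\beta\pi\dd y+O(t^5)=M\alpha t^3-M\gamma t^4+O(t^5).
\]
By Lemma~\ref{lem:W}(b) with $\Sigma=-\mathcal Rf=O(t^5)$, we conclude that $\EE[z](t)\le E_0-\frac14M\gamma t^4+O(t^5)$.
\qed

\section{Sharpness: uniqueness under positive pressure}\label{sec:unique}

We prove Theorem~\ref{thm:C} by the relative energy method; see \cite{BDS11} for the case without free boundary. The term of the
functional that measures the distance between the liquid regions is weighted by the pressure, as in the stability estimate for
regular solutions in \cite{IPTT23}.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $(\chi,u,p)$ be an admissible weak solution, and let $\chi^*=\mathbf 1_{\Omega(t)}$.

\proofstep{Step 1: extensions}
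Extend $U$ to the vacuum region by solving the Stokes problem there, with boundary values $U$ on $\Gamma(t)$ and $0$ on the dry walls. This
is possible because the region is connected and $\int_{\Gamma(t)}U\cdot n=0$. The extended field is divergence-free, tangent to $\partial D$,
Lipschitz in $(t,x)$, and smooth up to $\Gamma(t)$ from each side. The derivative $\mathrm D_t=\partial_t+U\cdot\nabla$ is tangent to the moving surface.
Hence $B=\mathrm D_tU+g\ee$ is continuous across it, and so Lipschitz.

Since $-\partial_nP\ge c$ on $\Gamma(t)$, we can extend $P$ smoothly so that it is negative in the vacuum and $|P|\ge c'\dist(\cdot,\Gamma(t))$ on $\overline D$,
with $c'>0$. The Lipschitz function $\mathrm D_tP$ vanishes on $\Gamma(t)$, and the Lipschitz field $B+\nabla P$ vanishes in $\Omega(t)$. Therefore
\begin{equation}\label{eq:ext}
|\mathrm D_tP|\le C|P|,\qquad|B+\nabla P|^2\le C(1-\chi^*)|P| .
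\end{equation}

\proofstep{Step 2: the relative energy}
Let $w=u-\chi U$, which vanishes where $\chi=0$, and
\[
Y_1=\frac12\int|w|^2,\qquad Y_2=\int(\chi^*-\chi)P=\int|\chi^*-\chi|\,|P| .
\]
Test the momentum equation with $U$; the pressure $p$ drops out. Test the mass equation with $\frac12|U|^2$ and with $gx_d$. Together with
$E(t)\le E_0$, this gives, for a.e.\ $t\le T$,
\[
Y_1(t)\le-\int_0^t\!\!\int\big(w\cdot B+w\otimes w:\nabla U\big).
\]
Testing the mass equations of both solutions with $P$ gives
\[
Y_2(t)=\int_0^t\!\!\int\big((\chi^*-\chi)\mathrm D_tP-w\cdot\nabla P\big).
\]

\proofstep{Step 3: conclusion}
By \eqref{eq:ext}, $|w\cdot(B+\nabla P)|\le|w|^2+C\chi(1-\chi^*)|P|$. Adding the two relations, we get $Y_1+Y_2\le C\int_0^t(Y_1+Y_2)$. By Gronwall's
inequality, $\chi=\chi^*$ and $u=\chi^*U$. Then $\nabla(p-\chi^*P)=0$, and both pressures vanish in the vacuum, so $p=\chi^*P$.
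\end{proof}

\begin{remark}[A submerged vortex]\label{rem:vortex}
Let $g>0$ and $\Omega=\{x_d<\ell\}$ with $0<\ell<h$. Let $r$ be the distance, in the $(x_1,x_d)$-plane, to a point $x^*\in\Omega$. Let $a(r)$ be a smooth
nonzero function supported in a small annulus around $x^*$. For $s\ge0$,
\[
U=s\,a(r)\big(-(x_d-x_d^*),0,\dots,0,x_1-x_1^*\big),\qquad P=g(\ell-x_d)-s^2\int_r^\infty r'a(r')^2\dd r'
\]
is a smooth steady solution with a flat surface, and $-\partial_nP=g$ for every $s$. Let $s_*\in(0,\infty)$ be the largest $s$ for which $P\ge0$.
For $s<s_*$ this flow is the only admissible solution with its datum, by Theorem~\ref{thm:C}. For $s>s_*$ there are infinitely many, by
Theorem~\ref{thm:B}.
\end{remark}

\appendix

\section{The convex integration step}\label{sec:CI}

We prove Proposition~\ref{prop:CI}. Let $\UU=\{z:0<\rho<1\}$, an open convex set. We measure the distance from the pure states by
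\[
\delta(z)=(1-\rho)k+\sqrt{k\,c(z)}+c(z),\qquad k=\rho+\frac{|m|^2}\rho .
\]
The functions $W$ and $\delta$ are continuous on $\{0<\rho\le1\}$, and $\delta\le C(1+|S|+|m|^2/\rho)$. By \eqref{eq:W},
\begin{equation}\label{eq:Rc}
(1-\rho)|R|\le Cc(z).
\end{equation}
In this appendix $C$ depends only on $d$.

\subsection{Laminates}

The \emph{wave cone} $\Lambda$ consists of the triples $(\bar\rho,\bar m,\bar S)$ for which there are $s\in\RR$ and $\xi\ne0$ with
\[
s\bar\rho+\bar m\cdot\xi=0,\qquad s\bar m+\bar S\xi=0 .
\]
A \emph{laminate} with barycenter $z$ is a probability measure obtained from the Dirac mass at $z$ by finitely many splittings. A
splitting replaces an atom $\theta z_1+(1-\theta)z_2$, where $z_1-z_2\in\Lambda$, by the atoms $z_1$ and $z_2$ in the proportions $\theta$ and $1-\theta$.

\begin{lem}\label{lem:laminate}
For $z\in\UU$ and $\eta>0$ there is a laminate $\nu$ with barycenter $z$, supported in $\UU$, such that
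\[
\int W\dd\nu\le W(z)+\eta,\qquad\int\delta\dd\nu\le\eta,\qquad\int|z'-z|\dd\nu(z')\le C\delta(z)+\eta .
\]
\end{lem}

\begin{proof}
In Steps 1--3 we construct a laminate supported in $K$ that satisfies the first and third bounds.

\proofstep{Step 1: liquid at rest}
Consider a state $(1,0,L)$. Write $L=\mu I+\sum_{i\ge2}r_i\xi_i\otimes\xi_i$, with an orthonormal basis $(\xi_i)$ and $r_i\ge0$, so that $\mu=\lambda_{\min}(L)$.
The state is the average of the $2^{d-1}$ pure states
\[
(1,w,w\otimes w+\mu I),\qquad w=\sum_{i\ge2}\pm\sqrt{r_i}\,\xi_i .
\]
All of them satisfy $m\cdot\xi_1=0$ and $S\xi_1=\mu\xi_1$, so this average is a laminate. At each atom $(1,m',S')$,
\begin{equation}\label{eq:liquid}
\frac12|m'|^2=c_L:=\frac12\tr L-\frac d2\lambda_{\min}(L),\qquad|S'-L|\le4c_L .
\end{equation}

\proofstep{Step 2: a mixture at rest}
Let $z=(\rho,0,R)\in\UU$. Write $R=\lambda I+R_+$, and choose an orthonormal basis $(\xi_i)$ with $R_+\xi_1=0$. Put
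\[
Q_j=\frac{I-\xi_j\otimes\xi_j}{d-1},\qquad R^0=0,\qquad R^j=R_++\lambda(Q_1+\dots+Q_j)\quad(1\le j\le d).
\]
Since $\sum_jQ_j=I$, we have $R^d=R$. Moreover $(R^j-R^{j-1})\xi_j=0$ for $1\le j\le d$. Let $a_1,\dots,a_d>0$ have sum $\rho$, and let
$w_j=1-\rho+a_1+\dots+a_j$ for $0\le j\le d$. Define
\[
y_j=\Big(\frac{a_1+\dots+a_j}{w_j},0,R^j\Big),\qquad l_j=(1,0,L_j),\qquad L_j=R^{j-1}+\frac{w_j}{a_j}(R^j-R^{j-1}).
\]
Then $y_d=z$, $y_0=0$ and $w_jy_j=a_jl_j+w_{j-1}y_{j-1}$. Also $l_j-y_{j-1}\in\Lambda$, with $s=0$ and $\xi=\xi_j$. Splitting $y_d,\dots,y_1$ in turn
gives a laminate with weight $1-\rho$ at the vacuum and weight $a_j$ at $l_j$. We split each $l_j$ by Step~1 and call the result $\nu$.

Now let $a_1,\dots,a_{d-1}\to0$, so that $a_d\to\rho$. Since $a_jL_j=w_jR^j-w_{j-1}R^{j-1}$,
\[
a_dL_d\to\rho R+(1-\rho)\lambda Q_d,\qquad a_jL_j\to(1-\rho)\lambda Q_j\ \ (1<j<d),\qquad a_1L_1\to(1-\rho)(R_++\lambda Q_1).
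\]
The smallest eigenvalue of $\lambda Q_j$ is $-\lambda_-/(d-1)$. Hence $\sum_ja_j\lambda_{\min}(L_j)\ge\omega(\rho,\lambda)-o(1)$. As $\sum_ja_jL_j=R$,
Lemma~\ref{lem:W}(a) and \eqref{eq:liquid} give
\begin{equation}\label{eq:lamenergy}
\int\frac12|m'|^2\dd\nu=\sum_ja_jc_{L_j}\le c(z)+o(1).
\end{equation}
The same limits give $\sum_ja_j|L_j-R|\le C(1-\rho)|R|+o(1)$. The liquid atoms have total weight $\rho$. With \eqref{eq:Rc}--\eqref{eq:lamenergy},
we obtain
\begin{equation}\label{eq:lamL1}
\int|\rho'-\rho|\dd\nu=2\rho(1-\rho),\qquad\int|m'|\dd\nu\le\sqrt{2\rho\,c(z)}+o(1),\qquad\int|S'-R|\dd\nu\le Cc(z)+o(1).
\end{equation}

\proofstep{Step 3: moving states}
For general $z\in\UU$ let $v=m/\rho$. The linear map
\[
(\rho',m',S')\mapsto(\rho',\ m'+\rho'v,\ S'+m'\otimes v+v\otimes m'+\rho'v\otimes v)
\]
preserves $K$ and $\Lambda$, and sends $(\rho,0,R)$ to $z$. Apply it to the laminate of Step~2. Since $\int m'\dd\nu=0$, the mean of $W$ increases by
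exactly $\frac12\rho|v|^2$, so it is at most $W(z)+o(1)$. Since $k=\rho(1+|v|^2)$, \eqref{eq:lamL1} shows that the mean distance to $z$ is at most
$C\delta(z)+o(1)$.

\proofstep{Step 4: moving into $\UU$}
Replace each atom $z'$ by $z+\vartheta(z'-z)$, with $0<\vartheta<1$. This gives a laminate in $\UU$ with barycenter $z$. Let $\vartheta\to1$. At a liquid
atom, $W$ and $\delta$ converge to $W(z')$ and $\delta(z')=0$ by continuity. The vacuum atom is replaced by $(1-\vartheta)z$, where $k$ and $c$ are
$O(1-\vartheta)$, so that $W$ and $\delta$ tend to zero. The three bounds follow for $\vartheta$ close to $1$.
\end{proof}

\subsection{Localized waves}

A \emph{wave} in an open set $B\subset\RR^{1+d}$ is a solution $w=(\tilde\rho,\tilde m,\tilde S)\in C_c^\infty(B)$ of \eqref{eq:lin}, with $b=-g\ee$, such that
$\tilde\rho=\D\D\Phi$ for a \emph{potential} $\Phi\in C_c^\infty(B;\mathrm{Sym}_d)$. In particular $\int\tilde\rho\,x_d\dd x=0$, so waves do not change the
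potential energy. We write $B(t)$ for the time slices of $B$. A bounded open set is \emph{good} if every time slice of its boundary is
a null set in $\RR^d$. Balls are good.

\begin{lem}\label{lem:wave}
Let $\nu$ be a laminate with barycenter $z$, atoms $z_i$ and weights $\nu_i$. Let $B$ be good and $\eta>0$. There are a wave $w$ in $B$, with
$\|\Phi\|_{C^1}\le\eta$, and disjoint good sets $B_i\subset B$ such that:
\begin{enumerate}[label=(\roman*)]
\item $z+w$ lies within distance $\eta$ of the convex hull of the $z_i$;
\item $|z+w-z_i|\le\eta$ on $B_i$;
\item $\big||B_i(t)|-\nu_i|B(t)|\big|\le\eta$ for every $t$.
\end{enumerate}
\end{lem}

\begin{proof}
\proofstep{Step 1: one splitting, without gravity}
Let $z=\theta z_1+(1-\theta)z_2$ with $z_1-z_2=(\bar\rho,\bar m,\bar S)\in\Lambda$. We identify triples with symmetric matrices of size $1+d$, and write
\[
M=\begin{pmatrix}\bar\rho&\bar m^T\\ \bar m&\bar S\end{pmatrix}.
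\]
For $g=0$, \eqref{eq:lin} says that the matrix field is divergence-free in $y=(t,x)$. There is a unit vector $\varpi=(s,\xi)$ with $\xi\ne0$ and
$M\varpi=0$. For a scalar function $\psi$ set, with derivatives in $y$,
\[
\mathcal L\psi=(\Delta_y\psi)M-M\nabla_y^2\psi-(\nabla_y^2\psi)M+(M:\nabla_y^2\psi)I .
\]
This field is symmetric and divergence-free, since the divergences of its first two terms cancel, as do those of the last two. Its
density entry is $\D\D\Phi$ with $\Phi=(\bar\rho I+\bar S)\psi$, the time derivatives having cancelled. If $\psi=H(\varpi\cdot y)$, then
$\mathcal L\psi=H''(\varpi\cdot y)M$.

Choose $H$ smooth and $1$-periodic, with $-\theta\le H''\le1-\theta$, such that $H''=1-\theta$ and $H''=-\theta$ on open intervals $I_1$ and $I_2$ of
lengths close to $\theta$ and $1-\theta$. Let $N_r$ be the closed $r$-neighborhood of $\partial B$. The functions $t\mapsto|N_r(t)|$ are upper
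semicontinuous and decrease to zero as $r\to0$, hence uniformly by Dini's theorem. So there is a finite union of open balls $B'\Subset B$
with $\sup_t|(B\setminus B')(t)|$ as small as we wish. Let $\phi\in C_c^\infty(B;[0,1])$ equal $1$ on $B'$, and put
\[
w=\mathcal L\big(n^{-2}\phi\,H(n\varpi\cdot y)\big),\qquad B_i=B'\cap\{n\varpi\cdot y\in I_i+\ZZ\} .
\]
Then $w=\phi H''M+O(1/n)$, $\|\Phi\|_{C^1}=O(1/n)$, and $z+w=z_i$ exactly on $B_i$. Since $\xi\ne0$, the sets $B_i$ are good, and
$|B_i(t)|\to|I_i|\,|B'(t)|$ as $n\to\infty$. The convergence is uniform in $t$, because the family $\{\mathbf 1_{B'(t)}\}$ is compact in $L^1(\RR^d)$. This
gives (i)--(iii), with equality $z+w=z_i$ in (ii).

\proofstep{Step 2: general laminates and gravity}
Since the new state is exactly constant on the good sets $B_i$, we can perform the next splitting inside one of them. By induction
on the number of splittings, the lemma holds for $g=0$. For $g>0$, subtract from the stress the field $gT$, where
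\[
T=\ee\otimes\D\Phi+\D\Phi\otimes\ee-\partial_d\Phi .
\]
It is symmetric and satisfies $\D T=(\D\D\Phi)\ee=\tilde\rho\,\ee$. Its size is at most $C\|\Phi\|_{C^1}$, which is as small as we wish.
\end{proof}

\begin{lem}[Perturbation step]\label{lem:perturb}
Let $\mathcal O\subset(0,\infty)\times D$ be bounded and open. Let $z:\mathcal O\to\UU$ be continuous, with $\int_{\mathcal O}\delta(z)<\infty$, and let $\eta>0$. There is a
finite sum $w$ of waves in balls contained in $\mathcal O$, with potential $\|\Phi\|_{L^\infty}\le\eta$, such that $z+w$ takes values in $\UU$ and
\[
\int_{\mathcal O}\delta(z+w)\le\eta,\qquad\int_{\mathcal O}|w|\le C\int_{\mathcal O}\delta(z)+\eta,\qquad
\int_{\mathcal O(t)}W(z+w)\le\int_{\mathcal O(t)}W(z)+\eta\quad\text{for all }t .
\]
\end{lem}

\begin{proof}
Let $\eta'>0$. For $y\in\mathcal O$, let $\nu_y$ be the laminate of Lemma~\ref{lem:laminate} for $z(y)$ and $\eta'$. The convex hull of its support has a
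compact neighborhood in $\UU$, on which $W$ and $\delta$ are bounded and uniformly continuous. If $B$ is a small enough ball centered at
$y$, then $z$ is as close as we wish to $z(y)$ on $B$. Hence, for any $\eta''>0$, Lemma~\ref{lem:wave} gives a wave $w_B$ in $B$ such that
$z+w_B\in\UU$ and, for all $t$,
\begin{gather*}
\int_{B(t)}W(z+w_B)\le\int_{B(t)}\big(W(z)+2\eta'\big)+\eta'',\qquad\int_{B(t)}\delta(z+w_B)\le2\eta'|B(t)|+\eta'',\\
\int_{B(t)}|w_B|\le\int_{B(t)}\big(C\delta(z)+2\eta'\big)+\eta'' .
\end{gather*}
By Vitali's covering theorem, there are finitely many disjoint balls of this kind outside which the integral of $\delta(z)$ is at most
$\eta'$. Let $w$ be the sum of their waves. We choose $\eta'$ small first, then the balls, and then $\eta''$ small in terms of their number.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:CI}}

\proofstep{Step 1: iteration on a strip}
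Fix $\kappa\in(0,1)$. For $j\in\ZZ$ let $I_j=(2^j,2^{j+1})$ and $\eta_j=\kappa\min\{2^{-|j|},\inf_{I_j}\eta\}$. Let $\mathcal O_j\subset I_j\times D$ be an open set of
full measure on which $z$ is continuous with values in $\UU$. Starting from $z_0=z$, apply Lemma~\ref{lem:perturb} on $\mathcal O_j$ with the
parameters $2^{-n}\eta_j$, $n\ge1$. This gives a sequence $z_n$ with
\[
\int_{\mathcal O_j}\delta(z_n)\le2^{-n}\eta_j\quad(n\ge1),\qquad\sum_{n\ge0}\|z_{n+1}-z_n\|_{L^1(\mathcal O_j)}\le C\int_{\mathcal O_j}\delta(z)+C\eta_j .
\]
Thus $z_n$ converges in $L^1$ and a.e.\ to some $z_\infty$, and $\delta(z_n)\to0$ a.e.

\proofstep{Step 2: the limit is pure}
Consider a point where both convergences hold. If $\rho_\infty>0$, then $\delta(z_\infty)=0$ by continuity. This forces $\rho_\infty=1$ and $R=\lambda I$, so
$z_\infty\in K$. If $\rho_\infty=0$, then $|m_n|^2/\rho_n\to0$ by the definition of $\delta$, and $R_n\to0$ by \eqref{eq:Rc}, so $z_\infty=0$. We may therefore
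write $z_\infty=(\chi,u,u\otimes u+pI)$, with $\chi\in\{0,1\}$ and with $u=0$, $p=0$ where $\chi=0$.

\proofstep{Step 3: the equations and the energy}
Do this on every strip. Since $\delta(z)$ is integrable on bounded time intervals, $z_\infty-z$ is a series of waves that converges in
$L^1((0,T)\times D)$ for every $T$. Hence $z_\infty$ satisfies \eqref{eq:weak} with the same datum as $z$. Waves preserve the potential energy, and
$W\ge\frac12|m|^2$. By Fatou's lemma,
\[
E(t)\le\liminf_n\EE[z_n](t)\le\EE[z](t)+\eta_j\le\EE[z](t)+\eta(t)\qquad\text{for a.e.\ }t\in I_j .
\]
In particular $u\in L^\infty(0,\infty;L^2)$, and $pI=S_\infty-u\otimes u$ is integrable on bounded time intervals. So $(\chi,u,p)$ is a weak solution.

\proofstep{Step 4: infinitely many solutions}
Summing the potentials, we have $\chi-\rho=\D\D\Phi$ with $\|\Phi\|_{L^\infty}\le\kappa$. As $\kappa\to0$, the functions $\chi$ therefore converge to $\rho$ in
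the sense of distributions. None of them equals $\rho$, because $0<\rho<1$ a.e. Hence infinitely many of them are distinct.
\qed

\end{document}
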